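\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\jz}{\langle z\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Lipschitz stability of KP-I multi-lumps]{Lipschitz Orbital Stability of Degenerate Multi-Lumps for the KP-I Equation in the $L^2$ and Energy Spaces}
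\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multi-lumps of the KP-I equation, including the degenerate ones in which several lumps share a velocity, are orbitally stable in $L^2(\R^2)$ and in the energy space. The bound is linear in the perturbation, and it is uniform as lumps separate or velocities coalesce. Removing the lumps by B\"acklund transformations gives a sharp inequality between the mass and the eigenvalues of the Lax operator. We show that its defect controls the squared distance to the $N$-lumps, which form an analytic manifold of dimension $4N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stability of rational solutions of the first Kadomtsev--Petviashvili (KP-I) equation
\begin{equation}\label{KP}
(u_t+6uu_x+u_{xxx})_x=3u_{yy},
\end{equation}
where $u(t,x,y)$ is real and $(x,y)\in\R^2$. The equation was derived in \cite{KP} for long waves with weak transverse variation, and it applies to shallow water with strong surface tension. It is integrable \cite{Dr}. It has travelling waves that decay in all directions, called lumps, as well as nonlinear superpositions of any number of them \cite{MZ}.

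\medskip
\noindent{\bf Global existence and main result.}
The energy space $E^1$ consists of the real functions with
$\|u\|_{E^1}=\|u\|_2+\|u_x\|_2+\|\partial_x^{-1}u_y\|_2<\infty$.
Let $E^\infty$ be the space of $u$ with $\partial_x^ju\in E^1$ for all $j\ge0$. The mass is $\|u\|_2^2$ and the energy is
\[
H(u)=\int_{\R^2}\tfrac12u_x^2+\tfrac32(\partial_x^{-1}u_y)^2-u^3 .
\]

\begin{proposition}[\cite{IKT}]\label{GWP}
For $u_0\in E^\infty$, equation \eqref{KP} has a unique solution in $C(\R,E^\infty)$. For every $t_0>0$ the solution map extends continuously from $E^1$ to $C([-t_0,t_0],E^1)$. Mass and energy are conserved.
\end{proposition}

We use the Gram form of the multi-lumps \cite{ACTV,CZ,MS}. For $k$ in the upper half-plane $\C_+$ put
\[
e_\lambda=e^{i\lambda x-i\lambda^2y},\qquad \theta_k=x-2ky,\qquad
\cW_k=\operatorname{span}\{\partial_\lambda^je_\lambda|_{\lambda=k}:j\ge0\}.
\]
A nonzero element of $\cW_k$ is $e_k$ times a polynomial, whose degree we call its degree. Let $W=\bigoplus_kW_k$, with $W_k\subset\cW_k$, be finite dimensional, and let $(\psi_i)$ be a basis of $W$. The associated \emph{multi-lump} is
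\begin{equation}\label{gram}
U_W=2\partial_x^2\log\det\Big(\int_x^\infty\psi_i\bar\psi_j\,dx'\Big).
\end{equation}
Each $W_k$ has a basis with degrees $d_1<\dots<d_\ell$. Set
\begin{equation}\label{Nk}
N_k=\sum_{j=1}^{\ell}(d_j-j+1),\qquad N=\sum_kN_k,\qquad P_{U_W}(\lambda)=\prod_k(\lambda-k)^{N_k}.
\end{equation}
We call $U_W$ an \emph{$N$-lump}, and the list of roots of $P_{U_W}$ its \emph{spectrum}. By Corollary \ref{cor:lumps} these depend only on the function $U_W$. The set of $N$-lumps is $\cM_N$, and $\cM_N(K)$ consists of those with spectrum in $K$. An $N$-lump is \emph{simple} if its spectrum consists of $N$ distinct points, and \emph{degenerate} otherwise.

\begin{remark}\label{rem:time}
Replacing $e_\lambda$ by $e^{4i\lambda^3t}e_\lambda$ turns \eqref{gram} into a solution of \eqref{KP} \cite{MS,ACTV}. The classical $N$-lumps of \cite{MZ} correspond to
\begin{equation}\label{simple}
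W=\bigoplus_{j=1}^N\C\,(\theta_{k_j}+\gamma_j)e_{k_j},\qquad k_j\text{ distinct},\quad\gamma_j\in\C,
\end{equation}
and evolve by $\dot\gamma_j=12k_j^2$. The $j$-th lump has velocity $12(|k_j|^2,\re k_j)$. Degenerate multi-lumps thus have coinciding velocities. This is the setting of the bound states of \cite{PS} and of the anomalous scattering of \cite{GPS,VA}, where lumps separate like a fractional power of $t$.
\end{remark}

Our main result covers all these solutions with one estimate.

\begin{theorem}\label{main}
Let $N\ge1$, let $K\subset\C_+$ be compact, and let $\|\cdot\|$ be either $\|\cdot\|_2$ or $\|\cdot\|_{E^1}$. There are $\varepsilon_0,C>0$, depending only on $N$ and $K$, with the following property. If $U\in\cM_N(K)$ and $u_0\in E^1$ satisfy
\[
\varepsilon:=\|u_0-U\|<\varepsilon_0,
\]
then the solution of \eqref{KP} with $u(0)=u_0$ satisfies
\[
\sup_{t\in\R}\ \inf_{V\in\cM_N}\Big(\|u(t)-V\|+|P_V-P_U|\Big)\le C\varepsilon .
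\]
\end{theorem}

It rests on a static result about the Lax operator $i\partial_y+\partial_x^2+u$. Its eigenvalues and their multiplicities are defined in Section \ref{sec:pre}.

\begin{theorem}\label{static}
Let $u\in L^2(\R^2)$ be real and have the eigenvalues $k_1,\dots,k_N\in\C_+$, each listed at most as often as its multiplicity.
\begin{enumerate}
\item[(a)] We have $\|u\|_2^2\ge16\pi\sum_j\im k_j$. Equality holds if and only if $u$ is an $N$-lump with spectrum $k_1,\dots,k_N$.
\item[(b)] If all $k_j$ lie in a compact set $K\subset\C_+$, there is $V\in\cM_N$ with
\begin{equation}\label{quant}
\|u-V\|_2^2+\Big|P_V-\prod_j(\lambda-k_j)\Big|^2\le C(N,K)\Big(\|u\|_2^2-16\pi\sum_j\im k_j\Big).
\end{equation}
\end{enumerate}
Moreover, $\cM_N$ is a real-analytic submanifold of $L^2$ of dimension $4N$, in which the simple $N$-lumps are dense.
\end{theorem}

\begin{remark}
Since $\cM_N$ is a finite-dimensional manifold, the rate $\varepsilon$ is optimal already at $t=0$. In the $L^2$ statement, the hypothesis $u_0\in E^1$ only provides a solution, and the constants do not depend on the energy. We make no claim about the path of $V$ in $\cM_N$ beyond the bound on $P_V$.
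\end{remark}

\noindent{\bf Prior work and motivation.}
The set of ground states of \eqref{KP} is stable in $E^1$ \cite{dBS,LWa}. Liu and Wei \cite{LW} used linearized B\"acklund transformations to prove that the single lump is nondegenerate and orbitally stable in $E^1$. Uniqueness of lumps is studied in \cite{LWY}. On the spectral side, Villarroel and Ablowitz \cite{VA} attached a winding number to the eigenvalues of rational potentials. Wilson \cite{Wi} showed that complex rational solutions of the KP hierarchy are parametrized by smooth Calogero--Moser spaces, which suggests the last assertion of Theorem \ref{static}.

Our starting point is the method by which Yang, Fan and Liu \cite{YFL} proved $L^2$ stability of the soliton of the derivative nonlinear Schr\"odinger equation. A B\"acklund transformation removes the soliton, and mass conservation keeps the remainder small. This idea goes back to Merle and Vega \cite{MV} and to Mizumachi and Pelinovsky \cite{MP}; see \cite{SWY} for an algebraic soliton. For the cubic Schr\"odinger equation on the line, Koch and Tataru \cite{KT} obtained stability uniformly through multiple eigenvalues.

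We also borrow three other ideas. Sharp eigenvalue bounds were derived by Darboux transformations in \cite{BL}. Killip and Vi\c{s}an \cite{KV} deduced stability of KdV multi-solitons from a profile decomposition of almost-optimizers. The passage from compactness and nondegeneracy to a quadratic remainder is that of Bianchi and Egnell \cite{BE}.

We know of no earlier stability theorem for degenerate multi-lumps. Two difficulties have to be overcome.
\begin{itemize}
\item Eigenfunctions decay only algebraically. At large scales the spectral problem becomes a $\bar\partial$ equation, for which $L^2$ potentials are critical.
\item An eigenvalue can have several Jordan blocks and can split under perturbation. The B\"acklund transformation then does not depend smoothly on the potential, so it cannot be inverted perturbatively as in \cite{MP,YFL}.
\end{itemize}

The argument has three steps:
\[
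\begin{array}{ccc}
u_0\text{ near }\cM_N&\xrightarrow{\ \text{B\"acklund transformations}\ }&\Phi(u_0)\lesssim\varepsilon^2\\[2pt]
&&\big\downarrow\ \text{\scriptsize time evolution}\\[2pt]
u(t)\text{ near }\cM_N&\xleftarrow{\ \text{compactness, nondegeneracy}\ }&\Phi(u(t))\lesssim\varepsilon^2 .
\end{array}
\]
First, we remove all the eigenvalues in a disc. The mass that remains is the defect $\Phi=\|u\|_2^2-16\pi\sum\im k_j$. Second, $\Phi$ is conserved. Third, we return from a small defect to a nearby multi-lump. For this we only linearize the transformation along perturbations that preserve the fastest decaying eigenfunction. Counting the remaining directions gives exactly $4N$.

Section \ref{sec:pre} sets up the spectral problem and the transformation. Section \ref{sec:down} removes the lumps and proves Theorem \ref{static}(a). Section \ref{sec:up} contains the return step, and Section \ref{sec:proof} completes the proofs.

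\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item We write $z=(x,y)$ and $\jz=(1+|z|^2)^{1/2}$, with dual variables $(\xi,\eta)$. The norm of $L^q(\R^2)$ is $\|\cdot\|_q$, and $\langle f,g\rangle=\int f\bar g$.
\item The conjugate transpose is denoted by $\dagger$. For a polynomial, $|P|$ is the Euclidean norm of its coefficients.
\item For $s\in\mathbb Z$, $\cO^s$ is the space of smooth $f$ with $|\partial^\alpha f|\le C_{\alpha,\epsilon}\jz^{s+\epsilon}$ for all $\alpha$ and all $\epsilon>0$.
\item $\cD$ always denotes an open disc whose closure lies in $\C_+$.
\item We write $a\lesssim b$ for $a\le Cb$. We pass to subsequences without relabelling.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{The spectral problem}
Equation \eqref{KP} has the Lax form $u_t=[B,L]$, where
\[
L=L(u)=i\partial_y+\partial_x^2+u,\qquad
B=-4\partial_x^3-6u\partial_x-3u_x+3i\,(\partial_x^{-1}u_y).
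\]
Let $Z$ be a square matrix without real eigenvalues, possibly a scalar $k$, and let $e_Z=\exp(iZx-iZ^2y)$. For a row vector $M$ of functions,
\[
L(Me_Z)=(L_ZM)e_Z,\qquad L_ZM:=LM+JMZ,\qquad J:=2i\partial_x .
\]
We write $L_Z^0$ when $u=0$. Put $\mu=|\xi|+|\eta+\xi^2|$, and let $X$ and $X'$ be the mutually dual Hilbert spaces with norms $\|\mu^{\pm1/2}\hat g\|_2$. Then $L^0_Z:X\to X'$ is an isomorphism. Its inverse $G_Z$ has symbol $-(\eta+\xi^2+2\xi Z)^{-1}=O(1/\mu)$.

By H\"ormander's theorem \cite[Theorem 1.11]{Ho}, a symbol in $L^{p,\infty}$, $1<p<\infty$, gives a bounded multiplier from $L^r$ to $L^q$ when $1<r\le2\le q<\infty$ and $\frac1r-\frac1q=\frac1p$. Since $\{\mu\le s\}$ has area $2s^2$, we obtain the first three of the following facts. The last one holds because $|\xi|\le\mu$.
\begin{equation}\label{map}
X\subset L^4,\quad L^{4/3}\subset X',\quad
G_Z:L^r\to L^q\ \ (1<r<2,\ \tfrac1q=\tfrac1r-\tfrac12),\quad\partial_xG_Z:L^2\to L^2 .
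\end{equation}
In the same way $\|G_{ib}\|_{L^{4/3}\to L^4}\lesssim|b|^{-1/2}$. If $M\in L^4$ and $L_Z^0M=F\in L^{4/3}$, then $M=G_ZF\in X$, because the difference has Fourier support in $\{0\}$.

Let $u\in L^2$, possibly complex. The embedding $X\subset L^2_{\rm loc}$ is compact, since $\mu\to\infty$ at infinity. Approximating $u$ by test functions shows that $u:X\to X'$ is compact. Hence $L_k:X\to X'$ is Fredholm of index zero for $k\notin\R$. It is invertible at $\lambda_0=ib$ when $|b|\gg1+\|u\|_2^2$, with a bound depending only on $b$ and $\|u\|_2$. With $A=L_{\lambda_0}^{-1}J$ we have
\begin{equation}\label{A}
L_k=L_{\lambda_0}\big(I+(k-\lambda_0)A\big),\qquad L_ZM=0\iff AM=M(\lambda_0-Z)^{-1}.
\end{equation}

We call $k\notin\R$ an \emph{eigenvalue of $u$} if $L_k$ is not invertible. By the analytic Fredholm theorem, $(\lambda_0-k)^{-1}$ is then an isolated eigenvalue of $A$ with a finite-dimensional generalized eigenspace $\cR_k(u)$. By \eqref{A} this space does not depend on $\lambda_0$. Its dimension $\nu_u(k)$ is the \emph{multiplicity} of $k$. Thus $u$ has the eigenvalues $k_1,\dots,k_N$ exactly when $L_ZM=0$ for some $M\in X^N$ with independent entries and some $Z$ with these eigenvalues.

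Suppose that $u$ has no eigenvalue on $\partial\cD$. Let $M$ be a basis of $\bigoplus_{k\in\cD}\cR_k$, with $L_ZM=0$. Using Riesz projections we can choose $M$ and $Z$ locally holomorphic in $u$. So the number of eigenvalues in $\cD$ is locally constant, the eigenvalues move continuously, and the power sums $F_j(u)=\tr Z^j$ are holomorphic.

Now let $u$ be real. The adjoint of $A$ is $JL_{\bar\lambda_0}^{-1}$, with generalized eigenspaces $J\cR_{\bar k}$. Therefore $\nu_u(\bar k)=\nu_u(k)$, and
\begin{equation}\label{pair}
\langle Jg,g_*\rangle\ \text{ is a perfect pairing of $\cR_k$ with $\cR_{\bar k}$.}
\end{equation}
Let $M_*$ be the dual basis, so that $\int M_*^\dagger JM=I$ and $L_{Z^\dagger}M_*=0$. Differentiate $L_ZM=0$ in a direction $h$ and pair with $M_*$. With $S=\int M_*^\dagger J\dot M$ this gives $\dot Z=ZS-SZ-\int hM_*^\dagger M$. Hence
\begin{equation}\label{grad}
dF_j(u)h=-j\int h\,MZ^{j-1}M_*^\dagger .
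\end{equation}

We shall use the following bootstrap. Let $M\in X$ solve
\begin{equation}\label{inh}
L_Z^0M=MA_1+\bar MA_2+F,
\end{equation}
where $\partial_x^jA_1,\partial_x^jA_2\in L^2\cap L^4$ and $\partial_x^jF\in L^{4/3}\cap L^2$ for all $j\geq0$. Suppose $\partial_x^iM\in L^4$ for $i\le j$. Then the $j$-th $x$-derivative of the right side is in $L^2$, so $\partial_x^{j+1}M\in L^2$ by \eqref{map}. The next $x$-derivative of the right side is then in $L^{4/3}$, so $\partial_x^{j+1}M\in L^4$. Using the equation for $M_y$, we get
\begin{equation}\label{boot}
\partial_x^jM\in L^4,\qquad\nabla\partial_x^jM\in L^2\qquad(j\ge0).
\end{equation}

\begin{lemma}\label{lem:iso}
If $u_0\in E^1$ has the eigenvalues $k_1,\dots,k_N\in\C_+$, then so does $u(t)$ for every $t$.
\end{lemma}

\begin{proof}
By Proposition \ref{GWP} and continuity of eigenvalues we may assume $u_0\in E^\infty$. Then $u\in C(\R,H^1)\cap C^1(\R,H^{-1})$. It suffices to show that $\frac d{dt}F_j(u(t))=0$ whenever $u(t)$ has no eigenvalue on $\partial\cD$. Indeed, each set $\{t:\nu_{u(t)}(k)\ge\nu\}$ is then open as well as closed.

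By \eqref{boot}, $M$ and $M_*$ are bounded, and $\rho=MZ^{j-1}M_*^\dagger\in H^1$. Interpolation between $H^1$ and $H^{-1}$ gives $\|u(t+s)-u(t)\|_2^2=o(s)$. So Taylor's formula and \eqref{grad} give $\frac d{dt}F_j=-j\int u_t\rho$.

Put $f=Me_Z$ and $f_*=M_*e_{Z^\dagger}$. Then $\rho=fZ^{j-1}f_*^\dagger$ and $u_tf=-LBf$. If $\zeta_R$ is a standard cutoff at scale $R$, then
\[
\int u_t\rho\,\zeta_R=-\int(Bf)Z^{j-1}\big([L,\zeta_R]f_*\big)^\dagger .
\]
The exponentials cancel in this product. What remains of $Bf$ lies in $L^2+L^4$. What remains of $[L,\zeta_R]f_*$ is $O\big(R^{-1}(|M_*|+|\partial_xM_*|)\big)$ and is supported in $R\le|z|\le2R$. By H\"older's inequality it tends to $0$ in $L^2\cap L^{4/3}$. Hence $\int u_t\rho=0$.
\end{proof}

\subsection{Behaviour at infinity}
Split $G_Z=G^\flat+G^\sharp$ with a smooth frequency cutoff near the origin. The low-frequency part $G^\flat$ has a kernel that is $O(\jz^{-1})$, and $\nabla G^\flat$ is a Mikhlin multiplier. The symbol of $G^\sharp$ is smooth with polynomially bounded derivatives. So for any $a$, $G^\sharp$ is a power of $1-\Delta$ followed by convolution with a kernel that is $O(\jz^{-a})$.

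\begin{lemma}\label{lem:asym}
Let $s\in\mathbb Z$, $k\notin\R$ and $\theta=\theta_k$.
\begin{enumerate}
\item[(a)] $G_Z$ maps $\cO^{-2}$ to $\cO^{-1}$. If $M\in\cO^s$ and $L_Z^0M\in\cO^{s-1}$, then $\nabla M\in\cO^{s-1}$.
\item[(b)] Let $m\in\cO^s$ and $L_k^0m\in\cO^{s-2}$. Then $\nabla^jm\in\cO^{s-j}$ for $j\le2$. There is $c\in\C$ such that, for $|z|\ge1$, $m-c\theta^s\in\cO^{s-1}$ and $\nabla(m-c\theta^s)\in\cO^{s-2}$.
\item[(c)] If $M\in X$ solves \eqref{inh} with $A_1,A_2,F\in\cO^{-2}$, then $M\in\cO^{-1}$.
\item[(d)] For $u\in\cO^{-2}$ and $l\ge0$ there is $q_l(u)\in\theta^l+\cO^{l-1}$, polynomial in $u$, with $L_k(u)q_l(u)\in\cO^{-2}$.
\end{enumerate}
The bounds are uniform when the data range over bounded sets.
\end{lemma}

\begin{proof}
(a) The first claim follows from the kernel bounds. For the second, let $R=|z_0|$ be large and let $\zeta$ be a cutoff adapted to the disc $|z-z_0|\le R/2$. Then $L_Z^0(\zeta M)$ and all its derivatives are $O(R^{s-1+\epsilon})$. So for finite $q\geq2$, every $W^{j,q}$ norm of $\nabla(\zeta M)=\nabla G_ZL_Z^0(\zeta M)$ is $O(R^{s-1+\epsilon+2/q})$. Take $q$ large and use Sobolev embedding.

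(b) Apply (a) to $m$ and then to $\nabla m$. With $\theta$ as a complex coordinate,
\begin{equation}\label{dbar}
i\partial_y+2ik\partial_x=-4(\im k)\,\partial_{\bar\theta}.
\end{equation}
Hence $\partial_{\bar\theta}m\in\cO^{s-2}$. Let $g$ be $\theta^{-s}m$, cut off near the origin. Then $g\in\cO^0$ and $\partial_{\bar\theta}g\in\cO^{-2}$. The Cauchy transform of $\partial_{\bar\theta}g$ is $O(\jz^{-1+\epsilon})$. It differs from $g$ by an entire function of sublinear growth, that is, by a constant $c$. Thus $m-c\theta^s\in\cO^{s-1}$, and (a) bounds its gradient.

(c) By \eqref{boot} and the equation, all derivatives of $M$ are in $L^4$. So $M\in\cO^0$, the right side of \eqref{inh} is in $\cO^{-2}$, and (a) applies.

(d) Start from $L_k\theta^l\in\cO^{l-2}$. Suppose the current error is $F\in\cO^s$ with $s\ge-1$. Let $g=G_k(\theta^{-s-2}F)$, with the argument cut off near the origin. By (a), $g\in\cO^{-1}$ and $\nabla g\in\cO^{-2}$. Hence $L_k(\theta^{s+2}g)-F\in\cO^{s-1}$. Subtract $\theta^{s+2}g$ and repeat.
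\end{proof}

Let $u\in\cO^{-2}$ be real. Denote by $S_k(u)$ the space of solutions $\psi=e_km$ of $L\psi=0$ with $m\in\bigcup_s\cO^s$. We call its nonzero elements \emph{seeds} at $k$. For any two smooth solutions $f,g$, the form
\[
\varpi(f,g)=f\bar g\,dx+i(f_x\bar g-f\bar g_x)\,dy
\]
is closed. Define polynomials $Q_j^k$ by $e_k/e_\lambda=\sum_jQ_j^k\,(\lambda-k)^j$. The leading part of $Q_j^k$ is $(-i\theta_k)^j/j!$.

\begin{lemma}\label{lem:deg}
Each seed $e_km$ has a \emph{degree} $d\in\mathbb Z$: the expansion in Lemma \ref{lem:asym}(b) holds with $s=d$ and a leading coefficient $c\ne0$. The functions $Q_j^km$, $0\le j<-d$, lie in $\cR_k(u)$. The degrees of a seed at $k$ and a seed at $\bar k$ never add up to $-1$.
\end{lemma}

\begin{proof}
Expanding $L_\lambda(me_k/e_\lambda)=0$ shows that $M=(Q_0^km,\dots,Q_j^km)$ solves $L_ZM=0$, where $Z$ is a Jordan block. Its entries lie in $\cR_k$ as soon as they lie in $\cO^{-1}$. Since $\cR_k$ is finite dimensional, $m$ cannot lie in every $\cO^s$. The least admissible $s$ is the degree.

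If the degrees of $f\in S_k$ and $g\in S_{\bar k}$ add up to $-1$, then $\varpi(f,g)=c\,d\theta/\theta+o(|z|^{-1})$ with $c\ne0$. This is impossible for a closed form on $\R^2$.
\end{proof}

In particular, the kernel of $L_k$ in $X$ corresponds to the seeds of negative degree. Each degree that occurs contributes exactly one dimension to $S_k(u)$. It follows that $S_k(0)=\cW_k$.

\subsection{The B\"acklund transformation}
We use the binary Darboux form \cite{MS}. Let $\psi=e_km$ be a seed of degree $d$ with $b=\im k>0$. Put $[f,g]=\int_x^\infty f\bar g\,dx'$, so that $d[f,g]=-\varpi(f,g)$ for seeds at points of $\C_+$. The function $\Omega=[\psi,\psi]$ is positive, since $m\neq0$ near infinity. Define
\begin{equation}\label{BT}
\tilde u=u+2\partial_x^2\log\Omega,\qquad\tilde\psi=\psi/\Omega,\qquad Tf=f-\tilde\psi\,[f,\psi].
\end{equation}
Let $\phi=\Omega^{-1/2}\psi$, $p=|\phi|^2$ and $v=u-p_x$. Then $\nabla\log\Omega=(-p,\,2\im\bar\phi\phi_x)$ and $\tilde u=v-p_x$. Substitution shows that each of the equations $L\psi=0$ and $L(\tilde u)\tilde\psi=0$ is equivalent to
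\begin{equation}\label{phi}
i\phi_y+\phi_{xx}+(v+\tfrac14p^2)\phi=0 .
\end{equation}
If $d\Pi=-\varpi(f,g)$, then $i\Pi_y+\Pi_{xx}=-2f\bar g_x$. This gives $L(\tilde u)Tf=(\tilde u-u+2p_x)f=0$. In the same way,
\begin{equation}\label{inv}
L(\tilde u)\tilde f=0,\quad d\Pi=-\varpi(\tilde f,\tilde\psi)\quad\Longrightarrow\quad L(u)(\tilde f+\psi\Pi)=0.
\end{equation}
Direct differentiation gives
\begin{equation}\label{ids}
d\frac{[f,\psi]}\Omega=-\varpi(Tf,\tilde\psi),\qquad[Tf,Tg]=[f,g]-\frac{[f,\psi][\psi,g]}{\Omega}.
\end{equation}
For $\im k<0$ we replace $\int_x^\infty$ by $\int_{-\infty}^x$. The reflection $x\mapsto-x$ carries all statements over to this case. Since $\int_{-\infty}^x|\tilde\psi|^2=1/\Omega$, the transformation of $\tilde u$ by $\tilde\psi$ returns $u$ and $\psi$.

\section{From a perturbed multi-lump to a small potential}\label{sec:down}

We keep the notation of \eqref{BT}, and begin with the action of the transformation on seeds.

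\begin{lemma}\label{lem:seeds}
We have $\tilde u\in\cO^{-2}$, and $\tilde\psi$ is a seed of $\tilde u$ at $\bar k$ of degree $-d$. For $\lambda\in\C_+$, $T$ maps $S_\lambda(u)$ onto $S_\lambda(\tilde u)$.
\begin{enumerate}
\item[(a)] If $\lambda\ne k$, then $T$ preserves degrees and multiplies leading coefficients by $\frac{\lambda-k}{\lambda-\bar k}$.
\item[(b)] If $\lambda=k$, then $T$ has kernel $\C\psi$ and lowers each degree other than $d$ by exactly one. It lowers the degree $d$ by more than one.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Omega=|e_k|^2\omega$, where $\omega=\int_0^\infty e^{-2bs}|m(x+s,y)|^2ds$. Such averages commute with derivatives and preserve each class $\cO^j$. So $\partial_x^j\omega\in\cO^{2d-j}$ for $j\le2$. Since $2b\omega=|m|^2+\omega_x$, the function $\omega$ is comparable to $\jz^{2d}$. The claims about $\tilde u=u+2\partial_x^2\log\omega$ and $\tilde\psi=e_{\bar k}m/\omega$ follow.

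For $f=e_\lambda g$ we have
\[
e_\lambda^{-1}Tf=g-\frac m\omega\int_0^\infty e^{i(\lambda-\bar k)s}(g\bar m)(x+s,y)\,ds,
\]
so $Tf\in S_\lambda(\tilde u)$. Let $y=0$ and $x\to+\infty$. If $\lambda\ne k$, the right side is asymptotic to $\frac{\lambda-k}{\lambda-\bar k}g$. If $\lambda=k$ and the degree of $f$ is not $d$, it is asymptotic to $-\frac m{2b}(g/m)_x$. If the degree is $d$, first subtract a multiple of $\psi$, noting that $T\psi=0$. This proves (a) and (b).

Let $\tilde f\in S_\lambda(\tilde u)$. The form $-\varpi(\tilde f,\tilde\psi)$ has coefficients in $(e_\lambda/e_k)\bigcup_s\cO^s$, and it has a primitive $\Pi$ in the same class. For $\lambda=k$, integrate from the origin. For $\lambda\ne k$, integrate from infinity in a direction in which $|e_\lambda/e_k|$ decays. By \eqref{inv}, $f=\tilde f+\psi\Pi\in S_\lambda(u)$. Since $(\Omega\Pi)_x=-f\bar\psi$, we have $\Omega\Pi=[f,\psi]$. Hence $Tf=\tilde f$.
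\end{proof}

The next proposition is the basis of the paper. A single integer governs the change of both the mass and the multiplicity.

\begin{proposition}\label{prop:shift}
For a seed of degree $d$ at $k\notin\R$,
\[
\|\tilde u\|_2^2=\|u\|_2^2+16\pi d\,|\im k|,\qquad\nu_{\tilde u}(k)=\nu_u(k)+d,
\]
and $\nu_{\tilde u}(\lambda)=\nu_u(\lambda)$ for $\lambda\ne k,\bar k$.
\end{proposition}

\begin{proof}
We may assume $b=\im k>0$.

\emph{Step 1: the mass.} For real $a$, the symmetry $u\mapsto u(x-2ay,y)$, $\psi\mapsto e_a\psi(x-2ay,y)$ shifts $k$ by $a$. So we may take $k=ib$. Put $\chi=e^{-ib^2y}\phi=m/\sqrt\omega$. Rewrite \eqref{phi} for $\chi$, multiply by $2\bar\chi_x$ and take real parts. The result is
\[
vp_x\,dx\wedge dy=d\Big[\im(\bar\chi\,d\chi)-\Big(|\chi_x|^2+\tfrac1{12}(p-2b)^2(p+4b)\Big)dy\Big].
\]
Both $\nabla\chi$ and $p-2b$ are in $\cO^{-1}$. On large circles $\im(\bar\chi\,d\chi)=p\,d(\arg m)$, and $m\sim c(x-2iby)^d$ has winding number $-d$. Stokes' theorem gives $\int vp_x=-4\pi bd$. Finally, $\tilde u^2-u^2=-4vp_x$.

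\emph{Step 2: transport of generalized eigenfunctions.} Let $\lambda\in\C_+$, and let $M$ be a basis of $\cR_\lambda(u)$ with $L_ZM=0$. Then $M\in\cO^{-1}$ by Lemma \ref{lem:asym}(c). For $f=Me_Z$ we have $Tf=\tilde Me_Z$, where
\[
\tilde M=M-mY,\qquad Y=\frac1\omega\int_0^\infty(\bar mM)(x+s,y)\,e^{i(Z-\bar k)s}ds\in\cO^{-d-1}.
\]
Thus $\tilde M\in\cO^{-1}$ and $L_Z(\tilde u)\tilde M=0$. So the entries of $\tilde M$ lie in $\cR_\lambda(\tilde u)$.

The space $\cK=\{c:\tilde Mc=0\}$ is $Z$-invariant, because $J$ is injective on $X$. For $c\in\cK$ we therefore have $T(fc)=0$. By Lemma \ref{lem:seeds}, $fc=\alpha(c)\psi$ for a linear form $\alpha$ on $\cK$, which vanishes unless $\lambda=k$. Hence $Mc=\psi\,\alpha(e_Z^{-1}c)$. For $\lambda\ne k$ this gives $\cK=0$. For $\lambda=k$ it gives
\[
Mc=\sum_j\alpha\big((Z-k)^jc\big)\,Q_j^km .
\]
Only terms with $j<-d$ can occur, since $Mc\in L^4$. So $\dim\cK\le\max(-d,0)$. We have shown that $\nu_{\tilde u}(\lambda)\ge\nu_u(\lambda)$ for $\lambda\ne k$, and that $\nu_{\tilde u}(k)\ge\nu_u(k)+d$ if $d\le0$.

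\emph{Step 3: the case $d>0$ and $\lambda=k$.} Now $\cK=0$. By Lemma \ref{lem:deg}, the functions $g_j=Q_j^{\bar k}m/\omega$, $0\le j<d$, are independent elements of $\cR_{\bar k}(\tilde u)$. For a parameter $\sigma$ put
\[
\Gamma=e_\sigma\bar{\tilde\psi}=\sum_{j\geq0}\bar g_j(\sigma-k)^j,\qquad\Theta=Ye_\sigma/e_k .
\]
Since $[f,\psi]/\Omega=Ye_Z/e_k$, the first identity in \eqref{ids} gives
\[
i(\tilde M_x\Gamma-\tilde M\Gamma_x)=-\Theta_y-\Theta_x(Z+\sigma).
\]
For $j<d$ the coefficient of $(\sigma-k)^j$ in $\Theta$ lies in $\cO^{-2}$. So do $\nabla\tilde M$ and $\nabla g_j$, by Lemma \ref{lem:asym}. Integrating over large discs yields $\langle J\tilde M,g_j\rangle=0$. Thus a subspace of $\cR_k(\tilde u)$ of dimension $\nu_u(k)$ annihilates a subspace of $\cR_{\bar k}(\tilde u)$ of dimension $d$. By \eqref{pair}, $\nu_{\tilde u}(k)\ge\nu_u(k)+d$.

The same inequalities for the inverse transformation, whose seed has degree $-d$ at $\bar k$, give equality throughout.
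\end{proof}

\begin{corollary}\label{cor:lumps}
The multi-lumps are exactly the potentials obtained from $0$ by finitely many transformations with seeds at points of $\C_+$. Moreover $U_W\in\cO^{-2}$, $\nu_{U_W}(k)=N_k$ for $k\in\C_+$, and $\|U_W\|_2^2=16\pi\sum_kN_k\im k$.
\end{corollary}

\begin{proof}
By \eqref{ids}, the Gram determinant of $\psi,f_1,\dots,f_j$ is $\Omega$ times that of $Tf_1,\dots,Tf_j$. So $U_W$ arises from $0$ by using the elements of bases of the $W_k$ one after another, in any order. Let $T_W$ be the composition of the corresponding operators $T$. By Lemma \ref{lem:seeds} it maps $\cW_k$ onto $S_k(U_W)$ with kernel $W_k$. Hence any further transformation of $U_W$ with a seed in $\C_+$ gives some $U_{W\oplus\C\psi}$.

Now use the basis of each $W_k$ in order of increasing degree. By Lemma \ref{lem:seeds}, its $j$-th element has degree $d_j-j+1$ when it is used. Proposition \ref{prop:shift} gives the rest.
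\end{proof}

For real $u\in L^2$ define the \emph{defect}
\[
\Phi(u)=\|u\|_2^2-16\pi\sum_{k\in\cD}\nu_u(k)\im k .
\]
If $u$ has no eigenvalue on $\partial\cD$, then $\Phi$ is real analytic near $u$, and \eqref{grad} gives
\begin{equation}\label{gradPhi}
\nabla\Phi(u)=2u+16\pi\im(MM_*^\dagger).
\end{equation}

\begin{proposition}\label{prop:trace}
Theorem \ref{static}(a) holds; in particular $\Phi\geq0$. Every simple $N$-lump has the form \eqref{simple}.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the eigenvalues.} Let $u\in\cO^{-2}$. If $k\in\cD$ is an eigenvalue, then $u$ has a seed of negative degree at $\bar k$. By Proposition \ref{prop:shift}, the corresponding transformation preserves $\Phi$ and lowers the number of eigenvalues in $\cD$. After finitely many steps we reach a potential $u^{(0)}$ with no eigenvalue in $\cD$. Hence
\begin{equation}\label{bog}
\Phi(u)=\|u^{(0)}\|_2^2 .
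\end{equation}
This proves the inequality for $u\in\cO^{-2}$. It extends to $L^2$ by density and continuity of eigenvalues.

If $u\in\cO^{-2}$ and $\Phi(u)=0$, then $u^{(0)}=0$. Reversing the steps and using Corollary \ref{cor:lumps}, we find $u=U_W$. If the eigenvalues are simple, each is used exactly once, so $W$ has the form \eqref{simple}. Conversely, multi-lumps give equality by Corollary \ref{cor:lumps}. It remains to show that every $u\in L^2$ giving equality lies in $\cO^{-2}$.

\emph{Step 2: smoothness.} Such a $u$ has no further eigenvalue in $\C_+$, by the inequality. Choose $\cD$ containing $k_1,\dots,k_N$. Then $u$ minimizes $\Phi$, so
\begin{equation}\label{EL}
u=-8\pi\im(MM_*^\dagger).
\end{equation}
With $\bM=(M,M_*)$ and $\bZ=Z\oplus Z^\dagger$ we have $\bM=-G_\bZ(u\bM)$.

Fix $2<q<\infty$, and write $u=u_1+u_2$ with $u_1\in C_c^\infty$ and $\|u_2\|_2$ small. By \eqref{map}, $I+G_\bZ u_2$ is invertible on $L^4$ and on $L^4\cap L^q$, and $G_\bZ(u_1\bM)\in L^4\cap L^q$. So $\bM\in L^q$.

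By \eqref{EL}, $u\bM$ is cubic in $\bM$ and $\bar\bM$. Suppose the $x$-derivatives of $\bM$ up to order $j$ lie in every $L^q$, $2<q<\infty$. Then $\partial_x^j(u\bM)\in L^2$, so $\partial_x^{j+1}\bM\in L^2$. Hence $\partial_x^{j+1}(u\bM)\in L^r$ for $1<r<2$, and $\partial_x^{j+1}\bM$ lies in every $L^q$. The equation then puts all derivatives of $\bM$ in these spaces. In particular they are bounded, and $\beta(R):=\sup_{|z|\ge R}|\bM|\to0$.

\emph{Step 3: decay.} Interpolation on unit discs gives $|\partial^\alpha\bM|\lesssim\beta(R)^{1-\epsilon}$ for $|z|\ge2R\geq2$. Estimate $G^\flat(u\bM)$ and $G^\sharp(u\bM)$ at $|z|\ge4R$, splitting the integrals at $|z'|=2R$. Since $\jz^{-1}\in L^3$, we get
\[
\beta(4R)\lesssim\big(R^{-1}\|\bM\|_3^3+\beta(R)\|\bM\|^2_{L^3(|z|>2R)}\big)+\big(R^{-1}+\beta(R)^2\big).
\]
So $\beta(4R)\le C/R+\beta(R)/8$ for large $R$, and $\beta(R)\lesssim1/R$. Therefore $\bM\in\cO^{-1}$ and $u\in\cO^{-2}$.
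\end{proof}

\section{From a small defect back to a perturbed multi-lump}\label{sec:up}

\subsection{Compactness}
We first show that eigenfunctions cannot spread out to large scales.

\begin{lemma}\label{lem:nonvan}
Let $k\in\C_+$ and let $u_n$ be bounded in $L^2$. Suppose $\|g_n\|_X=1$ and $L_k(u_n)g_n=Jr_n$, where $r_n\to0$ in $X$. Then, along a subsequence, some translates $g_n(\cdot+z_n)$ have a nonzero weak limit.
\end{lemma}

\begin{proof}
By the equation, $1\lesssim\|u_n\|_2\|g_n\|_4+o(1)$. So $\|g_n\|_4\gtrsim1$.

Suppose $\hat g$ is supported in $\{\mu\le s\}$. Write $g$ as a superposition of free Schr\"odinger waves with modulations $|\eta+\xi^2|\le s$. The $L^6$ Strichartz estimate gives $\|g\|_6\lesssim s^{1/2}\|g\|_2$, and hence $\|g\|_4\lesssim s^{3/8}\|g\|_2$. By dyadic summation, the frequencies $\mu>s$ contribute $O(s^{-1/8})$ to $\|g_n\|_4$. So a fixed smooth cutoff $g_n^\flat$ of $g_n$ to bounded frequencies satisfies $\|g_n^\flat\|_4\gtrsim1$. It is bounded in $\dot H^{1/2}$, and $g_n-g_n^\flat$ is bounded in $L^2$.

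A bounded sequence in $\dot H^{1/2}(\R^2)$ that does not tend to $0$ in $L^4$ has a nonzero weak limit after translation, dilation and extraction \cite{Ge}. Thus $R_n^{1/2}g_n^\flat(z_n+R_n\,\cdot)\rightharpoonup g\ne0$. The frequency cutoff excludes $R_n\to0$. If $R_n$ has a finite positive limit, we are done.

Suppose $R_n\to\infty$. Then $R_n^{1/2}g_n(z_n+R_n\,\cdot)\to g$ in $L^2_{\rm loc}$, and $R_nu_n(z_n+R_n\,\cdot)$ converges weakly in $L^2$. In the rescaled equation, the second-order term and the right side tend to $0$ as distributions. By \eqref{dbar},
\[
\partial_{\bar\theta}g=vg,\qquad v\in L^2,\quad g\in L^4 .
\]
This forces $g=0$, as in \cite{BU}. Indeed, take $\gamma$ with $\nabla\gamma\in L^2$ and $\partial_{\bar\theta}\gamma=v$. Then $e^{-\gamma}$ lies in every $L^q_{\rm loc}$, $q<\infty$, and $g\in W^{1,4/3}_{\rm loc}$, so $e^{-\gamma}g$ is entire. On discs with a fixed centre and large radius $R$, the mean of $\gamma$ is $O(\sqrt{\log R})$. By Jensen's inequality the mean of $\log|g|$ is at most $C-\frac12\log R$. Since $\log|e^{-\gamma}g|$ is subharmonic, it is identically $-\infty$. This is a contradiction.
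\end{proof}

\begin{proposition}\label{prop:prof}
Let $u_n$ be bounded in $L^2$, possibly complex, and have eigenvalues $k_j^n\to k_j\in\C_+$, $1\le j\le N$. Along a subsequence there are points $z_n^1,\dots,z_n^I$, with mutual distances tending to infinity, and a partition of $k_1,\dots,k_N$ into $I$ nonempty lists, such that $u_n(\cdot+z_n^i)\rightharpoonup U^i$ and $U^i$ has the $i$-th list as eigenvalues.

If moreover $u_n$ is real and $\|u_n\|_2^2\to16\pi\sum\im k_j$, then $U^i$ is a multi-lump whose spectrum is the $i$-th list, and
\begin{equation}\label{decomp}
\Big\|u_n-\sum_iU^i(\cdot-z_n^i)\Big\|_2\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Choose $M_n$ with orthonormal entries in $X$, and $Z_n$ with eigenvalues $k_j^n$, such that $L_{Z_n}(u_n)M_n=0$. By \eqref{A}, $(\lambda_0-Z_n)^{-1}$ is bounded. Since $\det(\lambda_0-Z_n)$ is bounded, Cramer's rule bounds $Z_n$. So we may assume $Z_n\to Z$.

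Suppose that $z_n^1,\dots,z_n^i$ have been chosen, with $u_n(\cdot+z_n^j)\rightharpoonup U^j$ and $M_n(\cdot+z_n^j)\rightharpoonup M^j$. Local compactness gives $L_Z(U^j)M^j=0$. So $\cK_i=\bigcap_{j\le i}\ker M^j\subset\C^N$ is $Z$-invariant, where $\cK_0=\C^N$.

If $\cK_i\ne0$, take a unit vector $c\in\cK_i$ with $Zc=kc$. Then $L_k(u_n)M_nc=JM_n(k-Z_n)c$. Lemma \ref{lem:nonvan} provides $z_n^{i+1}$ with $M^{i+1}c\ne0$. This sequence diverges from the earlier ones, because $M^jc=0$ for $j\le i$. The dimension drops at each step, so we reach $\cK_I=0$. Since $M^i$ is injective on $\cK_{i-1}/\cK_i$, the eigenvalues of $Z$ on this quotient are eigenvalues of $U^i$. They form the $i$-th list.

The square of the left side of \eqref{decomp} equals $\|u_n\|_2^2-\sum_i\|U^i\|_2^2+o(1)$. The last claims follow by applying Theorem \ref{static}(a) to each $U^i$.
\end{proof}

\subsection{Nondegeneracy}
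At a multi-lump with spectrum in $\cD$ we have $\Phi=0$, $\nabla\Phi=0$ and $\Phi''\ge0$. We bound the kernel of $\Phi''$ by linearizing \eqref{BT}, in the spirit of \cite{LW}.

\begin{proposition}\label{prop:ker}
If $U$ is an $N$-lump with spectrum in $\cD$, then $\dim_\R\ker\Phi''(U)\le4N$.
\end{proposition}

\begin{proof}
We use induction on $N$. For $N=0$ we have $U=0$ and $\Phi''(U)=2I$. Let $N\ge1$.

\emph{Step 1: decay of the kernel.} Let $h\in\ker\Phi''(U)$. Differentiating \eqref{gradPhi} and $L_\bZ\bM=0$ in the direction $h$ gives
\[
h=-8\pi\im(\dot MM_*^\dagger+M\dot M_*^\dagger),\qquad L_\bZ\dot\bM=-h\bM-J\bM\dot\bZ,\qquad\dot\bM\in X .
\]
Here $\bM\in\cO^{-1}$ and $J\bM\in\cO^{-2}$. So $\dot\bM\in\cO^{-1}$ by Lemma \ref{lem:asym}(c), and $h\in\cO^{-2}$.

\emph{Step 2: choice of the transformation.} Write $U=U_W$ and fix $k$ with $N_k>0$. Let $W'$ be obtained from $W$ by omitting the basis element of $W_k$ of top degree $d_\ell$, and let $U'=U_{W'}$. Then $U$ is the transform of $U'$ by a seed $\psi$ at $k$ of degree $d=d_\ell-\ell+1\ge1$, and $U'$ is an $(N-d)$-lump. We claim:
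\begin{enumerate}
\item[(A)] the elements of $S_k(U')$ of degree at most $d$ form a space $\Sigma$ of dimension $d+1$;
\item[(B)] $U$ has no seed at $\bar k$ of degree less than $-d$.
\end{enumerate}
By Lemma \ref{lem:seeds}, $T_{W'}$ lowers all degrees in $\cW_k$ by at least $\ell-1$, and it lowers degrees $\geq d_\ell$ by exactly $\ell-1$. So $\Sigma$ is the image of the elements of degree at most $d_\ell$. Its dimension is $d_\ell+1-(\ell-1)$, which proves (A). Likewise $T_W$ maps each degree $l>d_\ell$ to $l-\ell$. So $U$ has seeds at $k$ of every degree $\geq d$, and Lemma \ref{lem:deg} gives (B).

\emph{Step 3: linearized removal.} Let $\chi=\psi/\Omega=e_{\bar k}g$ be the inverse seed, of degree $-d$. Consider
\begin{equation}\label{lin}
L_{\bar k}(U)\dot g=F,\qquad F\in\cO^{-d-2}.
\end{equation}
We claim that there is a solution $\dot g\in\cO^{-d}$ under at most $d$ complex linear conditions on $F$.

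Let $\kappa=\dim\ker L_{\bar k}(U)$. Under $\kappa$ conditions there is a solution in $X$, hence in $\cO^{-1}$. Suppose we have a solution in $\cO^{-j}$ with $1\le j<d$, and let $c$ be its coefficient in Lemma \ref{lem:asym}(b). If $U$ has a seed of degree $-j$ at $\bar k$, we subtract a multiple of it to get $c=0$. Otherwise $c$ depends only on $F$, and we impose the condition $c=0$. In both cases we get a solution in $\cO^{-j-1}$. By (B), the first case occurs exactly $\kappa-1$ times. The number of conditions is therefore $\kappa+(d-1)-(\kappa-1)=d$.

Take $F=-hg$. On a subspace $\cN_1\subset\ker\Phi''(U)$ of real codimension at most $2d$, we can choose a solution $\dot g\in\cO^{-d}$ depending linearly on $h$. Put
\[
\dot\chi=e_{\bar k}\dot g,\qquad a=2\Omega\re\int_{-\infty}^x\dot\chi\bar\chi,\qquad h'=h+2a_{xx},\qquad\dot\psi=\Omega\dot\chi-a\psi .
\]
As in Lemma \ref{lem:seeds}, $\partial_x^ja\in\cO^{-j}$ for $j\le2$. So $h'\in\cO^{-2}$ and $\dot\psi\in e_k\cO^d$. Modulo $\epsilon^2$, the function $\chi+\epsilon\dot\chi$ solves the equation with potential $U+\epsilon h$, and its transformation produces $U'+\epsilon h'$ and $\psi+\epsilon\dot\psi$. The computation leading to \eqref{phi} and the formula for the inverse remain valid modulo $\epsilon^2$. Hence
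\begin{equation}\label{back}
L(U')\dot\psi=-h'\psi,\qquad h=h'+4\partial_x^2\frac{\re[\dot\psi,\psi]}{\Omega}.
\end{equation}

\emph{Step 4: $h'\in\ker\Phi''(U')$.} Put $u'_\epsilon=U'+\epsilon h'$, and take $q_l$ from Lemma \ref{lem:asym}(d). The operator
\[
\C^{d+1}\times X\to X',\qquad(c,r)\mapsto L_k(u'_\epsilon)\Big(\sum_{l=0}^dc_lq_l(u'_\epsilon)+r\Big),
\]
is polynomial in $\epsilon$ and Fredholm of index $d+1$. At $\epsilon=0$ its kernel embeds in $\Sigma$, by Lemma \ref{lem:asym}(c). By (A), the operator is then onto and its kernel is all of $\Sigma$. So every element of $\Sigma$ extends to a holomorphic family of solutions $e_km_\epsilon$ for $u'_\epsilon$.

By Lemma \ref{lem:asym}(b),(c) and Cauchy's formula, $\nabla^jm_\epsilon$ is holomorphic with values in $\cO^{d-j}$ for $j\le2$, and $|m_\epsilon-m_0|\lesssim|\epsilon|\jz^d$. Extend $\psi$ to such a family $\psi_\epsilon$. By \eqref{back}, $\dot\psi-\partial_\epsilon\psi_\epsilon|_{\epsilon=0}\in\Sigma$. After adding $\epsilon$ times an extension of this difference, we have $\partial_\epsilon\psi_\epsilon|_{\epsilon=0}=\dot\psi$.

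For small real $\epsilon$, $\psi_\epsilon$ is a seed of degree $d$. Let $u_\epsilon$ be the corresponding transform of $u'_\epsilon$. The bounds above and \eqref{back} give $u_\epsilon=U+\epsilon h+O(\epsilon^2)$ in $L^2$. By Proposition \ref{prop:shift}, $\Phi(u_\epsilon)=\Phi(u'_\epsilon)$. Comparing the terms of order $\epsilon^2$ gives
\[
\langle\Phi''(U')h',h'\rangle=\langle\Phi''(U)h,h\rangle=0 .
\]
Since $\Phi''(U')\ge0$, the claim follows.

\emph{Step 5: counting.} If $h'=0$, then $\dot\psi\in\Sigma$, and by \eqref{back} the class of $\dot\psi$ in $\Sigma/\C\psi$ determines $h$. So the map $h\mapsto h'$ on $\cN_1$ has a kernel of real dimension at most $2d$. Altogether,
\[
\dim\ker\Phi''(U)\le2d+2d+4(N-d)=4N.\qedhere
\]
\end{proof}

The set $\cM_N(K)$ is not compact modulo translations when $N\geq2$. The next lemma nevertheless makes the bound uniform.

\begin{lemma}\label{lem:gap}
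Let $K\subset\cD$ be compact. There are $\delta_0,c_0>0$ such that for every $V\in\cM_N(K)$:
\begin{enumerate}
\item[(a)] Each complex $u$ with $\|u-V\|_2<2\delta_0$ has exactly $N$ eigenvalues in $\cD$ and none on $\partial\cD$. On the ball of radius $\delta_0$, each derivative of $F_j$ and (for real $u$) of $\Phi$ is bounded independently of $V$.
\item[(b)] The spectral subspace $\cN_V$ of $\Phi''(V)$ for the interval $[0,c_0)$ has dimension at most $4N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:prof}, every sequence $V_n\in\cM_N(K)$ has a subsequence satisfying \eqref{decomp}, with $U^i\in\cM_{N_i}(K)$ and $\sum N_i=N$.

(a) Suppose $\|u_n-V_n\|_2\to0$ and $u_n$ has an eigenvalue on $\partial\cD$. By Proposition \ref{prop:prof}, so does some weak limit of translates of $u_n$. But such a limit is $0$ or a translate of some $U^i$, a contradiction. So $\delta_0$ exists, and the number of eigenvalues in $\cD$ is constant on the ball. There $F_j$ is holomorphic and bounded by $N\sup_\cD|\lambda|^j$, and Cauchy's estimates apply.

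(b) Otherwise there are $V_n$ and linear isometries $a\mapsto h_n(a)$ from $\R^{4N+1}$ to $L^2$ with $\langle\Phi''(V_n)h_n,h_n\rangle\to0$. We may assume that $h_n(a)(\cdot+z_n^i)\rightharpoonup h^i(a)$ for all $a$. Fix a unit vector $a$ and a small real $s$.

A weak limit of translates of $V_n+sh_n$ is either a translate of some $U^i+sh^i$, or has norm at most $|s|$. In the first case it has $N_i$ eigenvalues in $\bar\cD$. In the second it has none, by Theorem \ref{static}(a). Proposition \ref{prop:prof} therefore shows that the $N$ eigenvalues of $V_n+sh_n$ in $\cD$ converge to those of the $U^i+sh^i$. Hence
\[
\lim_n\Phi(V_n+sh_n)=\sum_i\Phi(U^i+sh^i)+s^2\Big(1-\sum_i\|h^i\|_2^2\Big).
\]
The left side is $O(|s|^3)$ by (a), and every term on the right is nonnegative. Letting $s\to0$ gives $h^i\in\ker\Phi''(U^i)$ and $\sum_i\|h^i\|_2^2=1$. So $\R^{4N+1}$ embeds in $\bigoplus_i\ker\Phi''(U^i)$. This contradicts Proposition \ref{prop:ker}.
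\end{proof}

\subsection{The manifold of multi-lumps}
It remains to fill these $4N$ directions with exact multi-lumps. We use the following consequence of \eqref{gram}. If bases of $W_n$ converge to a basis of $W$, in their exponents and coefficients, then $U_{W_n}\to U_W$ locally uniformly. The convergence is weak in $L^2$ if the masses are bounded, and strong if they converge to the mass of $U_W$.

\begin{lemma}\label{lem:glue}
\begin{enumerate}
\item[(a)] The map $(k_j,\gamma_j)_{j\le N}\mapsto U_W\in L^2$ given by \eqref{simple} is continuous and locally injective.
\item[(b)] Let each $U^i\in\cM_{N_i}$ be an $L^2$ limit of simple $N_i$-lumps, and let $|z_n^i-z_n^j|\to\infty$ for $i\ne j$. Then there are simple $(\sum N_i)$-lumps $V_n$ with $\|V_n-\sum_iU^i(\cdot-z_n^i)\|_2\to0$. Their spectra converge to the union of the spectra of the $U^i$.
\end{enumerate}
\end{lemma}

\begin{proof}
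(a) Continuity follows from the mass formula. The function $U_W$ determines its eigenvalues $k_j$. For any other $\lambda\in\C_+$, $T_We_\lambda$ is the unique seed of $U_W$ at $\lambda$ of degree $0$ with leading coefficient $\prod_j\frac{\lambda-k_j}{\lambda-\bar k_j}$. By analyticity in $\lambda$, the function $U_W$ thus determines $T_W$. So it determines the kernel $W$ of $T_W$.

(b) By (a) and a diagonal argument, we may assume that $U^i=U_{W^i}$ with $W^i$ of the form \eqref{simple}, and that the spectra are disjoint. The transform of $0$ by the seed $e_k$ is $0$. Let $T^i$ be the composition of the corresponding operators $T$, over all $k$ in the spectra of the $U^j$ with $j\ne i$. By Lemma \ref{lem:seeds}, $T^i$ is a degree-preserving bijection of $\cW_\lambda$ for every other $\lambda$.

Let $W_n$ be the sum over $i$ of the translates by $z_n^i$ of $(T^i)^{-1}W^i$, and let $V_n=U_{W_n}$. Translate $W_n$ by $-z_n^i$. Each line $\C(\theta_k+\gamma)e_k$ coming from some $j\ne i$ then has $|\gamma|\to\infty$, so it tends to $\C e_k$. Hence $V_n(\cdot+z_n^i)\rightharpoonup U^i$. Since $\|V_n\|_2^2=\sum_i\|U^i\|_2^2$, the claim follows.
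\end{proof}

\begin{proposition}\label{prop:local}
The set $\cM_N$ is a real-analytic submanifold of $L^2$ of dimension $4N$, in which the simple $N$-lumps are dense. For compact $K\subset\cD$ there are $\delta,C>0$ with the following property. For each real $u$ within distance $\delta$ of $\cM_N(K)$, the estimate \eqref{quant} holds for the $N$ eigenvalues of $u$ in $\cD$ and some $N$-lump.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to finite dimensions.} Let $V\in\cM_N(K)$, and write $u=V+a+w$ with $a\in\cN_V$ and $w\perp\cN_V$. By Lemma \ref{lem:gap}, $\partial_w^2\Phi\ge c_0/2$ on a ball whose radius does not depend on $V$. Also $\nabla\Phi(V+a)=O(\|a\|_2)$. So there is $\delta>0$, independent of $V$, such that for $\|a\|_2<\delta$ the function $w\mapsto\Phi(V+a+w)$ has a unique small minimizer $w(a)=O(\|a\|_2)$. It is analytic in $a$ by the implicit function theorem. Put $\varphi(a)=\Phi(V+a+w(a))\ge0$. Then
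\begin{equation}\label{LS}
\Phi(u)\ge\varphi(a)+\tfrac{c_0}4\|w-w(a)\|_2^2\qquad\text{if }\|u-V\|_2<\delta .
\end{equation}
By Lemma \ref{lem:gap}(a) and Theorem \ref{static}(a), the zeros of $\Phi$ within $\delta_0$ of $V$ are exactly the $N$-lumps there.

\emph{Step 2.} Suppose that some simple $N$-lump lies within $\delta$ of $V$. We claim that then $\dim\cN_V=4N$, $\varphi\equiv0$, and $V$ is a limit of simple $N$-lumps.

By \eqref{LS}, every $N$-lump within $\delta$ of $V$ satisfies $w=w(a)$ and $\varphi(a)=0$. So Lemma \ref{lem:glue}(a) gives a continuous injection of an open subset of $\R^{4N}$ into the zero set of $\varphi$. Since $\dim\cN_V\le4N$, invariance of domain shows that the dimension is $4N$ and that the zero set has an interior point. By analyticity $\varphi\equiv0$. The discriminant of $P_{V+a+w(a)}$ is analytic in $a$ and not identically zero, so it is nonzero on a dense set. The claim follows.

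\emph{Step 3: every $N$-lump is a limit of simple ones.} We use induction on $N$, the case $N=1$ being trivial. Let $V=U_W$ with $N\ge2$. By \eqref{Nk}, some $W_k$ has a basis element $\psi$ of degree $d_j\ge1$ such that $d_j-1$ is not a degree in $W_k$. Take $\chi\in\cW_k$ of degree $d_j-1$, and replace $\psi$ by $\psi+s\chi$ with $s\ge0$. The degrees do not change. So we obtain a path $V_s$ of $N$-lumps with fixed spectrum, continuous in $L^2$, with $V_0=V$.

As $s\to\infty$, $V_s$ converges weakly to the multi-lump with $\psi$ replaced by $\chi$. By \eqref{Nk} this is an $(N-1)$-lump, so its mass is positive and smaller than that of $V_s$. Therefore the decomposition \eqref{decomp} along a sequence $s_n\to\infty$ has at least two profiles. By induction and Lemma \ref{lem:glue}(b), the distance from $V_{s_n}$ to the simple $N$-lumps tends to $0$.

Consider the set of $s$ for which $V_s$ is a limit of simple $N$-lumps. It is closed, and by Step 2 it is nonempty and open. So it contains $0$.

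\emph{Step 4: conclusion.} Step 2 now applies to every $V$. Thus near $V$ the set $\cM_N$ is the analytic graph $a\mapsto V+a+w(a)$. By \eqref{LS}, the $N$-lump $V'=V+a+w(a)$ satisfies $\|u-V'\|_2^2\le4c_0^{-1}\Phi(u)$. The coefficients of $\prod_j(\lambda-k_j)$ are polynomials in $F_1,\dots,F_N$, so they are Lipschitz in $u$ by Lemma \ref{lem:gap}(a). This gives \eqref{quant}.
\end{proof}

\section{Proof of the stability theorems}\label{sec:proof}

Given $K$, fix a compact neighbourhood $K'\subset\C_+$ of $K$ and a disc $\cD\supset K'$.

\begin{proof}[Proof of Theorem \ref{static}]
By Propositions \ref{prop:trace} and \ref{prop:local}, only (b) remains. Suppose that \eqref{quant} fails with the constant $n$ for some $u_n$, and let $\Delta_n$ be the bracket on its right side. For any $V\in\cM_N(K)$ the left side is $O(1+\Delta_n)$. Hence $\Delta_n\to0$.

Along a subsequence the eigenvalues converge, and Proposition \ref{prop:prof} gives \eqref{decomp}. The profiles are limits of simple multi-lumps. So by Lemma \ref{lem:glue}(b), the distance from $u_n$ to $\cM_N(K')$ tends to $0$. For large $n$, the $N$ given eigenvalues are then all the eigenvalues of $u_n$ in $\cD$. Proposition \ref{prop:local} gives a contradiction.
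\end{proof}

For the energy norm we use a second defect, $\Psi=H-32\pi\im F_3$.

\begin{lemma}\label{lem:energy}
We have $\cM_N\subset E^1$. There are $c,C,\delta>0$ such that for $V\in\cM_N(K')$ and $h\in E^1$ with $\|h\|_2<\delta$,
\begin{equation}\label{coer}
c\|h\|_{E^1}^2-C\|h\|_2^2\le\Psi(V+h)\le C\|h\|_{E^1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
First let $V$ be simple, with spectrum in a fixed compact neighbourhood of $K'$ in $\cD$. Take $Z$ diagonal and put $\rho_j=M_j\bar M_{*j}$. Build $V$ from \eqref{simple}, using $k_j$ last, with seed $\psi$. Then $f=\partial_{\gamma_j}\psi$ is a seed of degree $0$. By \eqref{ids},
\[
\partial_{\gamma_j}V=2\partial_x^2\frac{[f,\psi]}\Omega=-2\partial_x\big(Tf\,\bar{\tilde\psi}\big)=c_j\partial_x\rho_j
\]
for some constant $c_j$, because $Tf$ and $\tilde\psi$ are the seeds of degree $-1$ at $k_j$ and $\bar k_j$.

Since $V_x=2\re\sum_j\partial_{\gamma_j}V$, we get $V=2\re\sum_jc_j\rho_j$. Each $\rho_j$ is asymptotic to a nonzero multiple of $\theta_{k_j}^{-2}$, so the $\rho_j$ and $\bar\rho_j$ are linearly independent. Comparison with \eqref{EL} gives $c_j=4\pi i$. By Remark \ref{rem:time} and \eqref{grad}, the solution through $V$ satisfies
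\[
V_t=2\re\sum_j12k_j^2\,\partial_{\gamma_j}V=32\pi\,\partial_x\im\nabla F_3(V).
\]

On the other hand, $V=2\partial_x^2\log\tau$, where $\tau$ is the Gram determinant divided by $\prod_j|e_{k_j}|^2$. This is a polynomial, and it is comparable to $\jz^{2N}$ because it is the product of the successive functions $\omega$. So the derivatives of $\log\tau$ of order $j\geq1$ are $O(\jz^{-j})$. Hence $V\in E^1$ and
\[
\nabla H(V)=-V_{xx}-3V^2+6\partial_y^2\log\tau\in L^2 .
\]
Equation \eqref{KP} reads $V_{tx}=\partial_x^2\nabla H(V)$. It follows that $\nabla\Psi(V)=0$. The curve $V^s=s^2V(sx,s^2y)$ is smooth in $E^1$ and has eigenvalues $sk_j$, so $\Psi(V^s)=s^3\Psi(V)$. Differentiating at $s=1$ gives $\Psi(V)=0$.

By Lemma \ref{lem:gap}(a) we now have
\[
\Psi(V+h)=\int\Big(\tfrac12h_x^2+\tfrac32(\partial_x^{-1}h_y)^2-(3V+h)h^2\Big)+O(\|h\|_2^2).
\]
We use the anisotropic Sobolev inequality $\|h\|_4^4\lesssim\|h\|_2\|h_x\|_2^2\|\partial_x^{-1}h_y\|_2$ (see \cite{MST}). It bounds the last term in the integral by $C\|h\|_2^{1/2}\|h\|_{E^1}^{3/2}$. Young's inequality gives \eqref{coer} for simple $V$.

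For general $V$, take simple $V_n\to V$ in $L^2$. Applying \eqref{coer} at $V_n$ with $h=V_m-V_n$ shows that $V_n$ is a Cauchy sequence in $E^1$. So $V\in E^1$, and \eqref{coer} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon_0$ be small. For either norm, $\|u_0-U\|_2\le\varepsilon$. By Lemma \ref{lem:gap}(a), $u_0$ has exactly $N$ eigenvalues $k_1,\dots,k_N$ in $\cD$. Since $\Phi$ and $\nabla\Phi$ vanish at $U$, the same lemma gives
\[
\Big|\prod_j(\lambda-k_j)-P_U\Big|\lesssim\varepsilon,\qquad\Phi(u_0)\lesssim\varepsilon^2 .
\]
By Lemma \ref{lem:iso}, $u(t)$ has the eigenvalues $k_1,\dots,k_N$ for all $t$. By conservation of mass,
\[
\|u(t)\|_2^2-16\pi\sum_j\im k_j=\Phi(u_0)\lesssim\varepsilon^2 .
\]
Theorem \ref{static}(b), applied with the compact set $\bar\cD$, provides $V(t)\in\cM_N$ with
\[
\|u(t)-V(t)\|_2+|P_{V(t)}-P_U|\lesssim\varepsilon .
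\]
This proves the theorem for the $L^2$ norm.

Now let $\varepsilon=\|u_0-U\|_{E^1}$. For small $\varepsilon_0$, the last estimate shows that $V(t)\in\cM_N(K')$ and that $k_1,\dots,k_N$ are all the eigenvalues of $u(t)$ in $\cD$. By conservation of energy, $\Psi(u(t))=\Psi(u_0)$. Applying Lemma \ref{lem:energy} at $V(t)$ and at $U$, we obtain
\[
c\|u(t)-V(t)\|_{E^1}^2\le\Psi(u_0)+C\|u(t)-V(t)\|_2^2\lesssim\varepsilon^2 .
\]
All constants depend only on $N$ and $K$.
\end{proof}

\end{document}
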